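\documentclass[11pt,a4paper]{article}
\usepackage{mathptmx}
\usepackage[a4paper,margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bfseries The Optimal Removal Exponent for Zero-Sum Cycles\par}
\vspace{0.55em}
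{\large With a Polynomial Removal Lemma for Every Tame Linear System\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Suppose that $A_1,\dots,A_k\subseteq\F_p^n$ support $\varepsilon p^n$ disjoint solutions of $x_1+\dots+x_k=0$. We prove that they support at least $\varepsilon^{C}p^{(k-1)n}$ solutions in all, where $C=1+(k-2)/c$ and $p^{1-c}$ is the growth constant of $k$-colored sum-free sets. No smaller exponent works. This determines the exponent in Green's arithmetic removal lemma for every prime $p$ and every $k\ge3$. The case $k=3$, which is the three-set counting form of the cap-set problem, is a theorem of Fox and Lov\'asz. The same argument gives a polynomial removal lemma for every linear system over a finite field in which any $t$ independent implied equations involve more than $2t$ variables. The main step extends the polynomial method from diagonal solution sets to solution sets in which two complementary groups of variables determine each other. Subspace sampling and submodularity of entropy then turn this into a count of all solutions.
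\end{abstract}

\section{Introduction and Main Result}

A \emph{cap set} is a subset of $\F_3^n$ in which $x+y+z=0$ has only the solutions $x=y=z$. Write $r_3(n)$ for the largest size of such a set and $\Lambda=\lim r_3(n)^{1/n}$ for its growth constant. Following constructions of Edel \cite{edel}, Tyrrell \cite{tyrrell} and Romera-Paredes et al.\ \cite{funsearch}, Lu \cite{lu} obtained $\Lambda>2.2292$. Ellenberg and Gijswijt \cite{eg}, building on Croot, Lev and Pach \cite{clp}, proved $\Lambda\le2.7551\ldots$. Determining $\Lambda$ is equivalent to a counting problem: a set of density $\alpha$ contains at least an $\alpha^{\sigma}$ fraction of all solutions, and the best exponent is $\sigma=1+1/(1-\log_3\Lambda)$ (Appendix~\ref{app:cap}). We do not improve either bound on $\Lambda$. We solve the version of this counting problem in which each variable has its own set, for an equation in any number of variables.

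Let $M$ be an $m\times k$ matrix of rank $m\ge1$ over $\F_q$, and let $G=\F_q^n$. An \emph{instance} is a tuple $\bA=(A_1,\dots,A_k)$ of subsets of $G$. Its solution set is
\[
 \Sol(\bA)=\{x\in A_1\times\dots\times A_k: Mx=0\}.
\]
A \emph{matching} is a set of solutions whose $j$-th entries are pairwise distinct for every $j$. Put
\[
 \delta(\bA)=\frac{|\Sol(\bA)|}{|G|^{k-m}},\qquad
 \varepsilon(\bA)=\frac{\text{largest size of a matching}}{|G|}.
\]
The \emph{removal exponent} $C(M)$ is the least $C$ such that $\delta(\bA)\ge\varepsilon(\bA)^C$ for all $n$ and all instances having a solution. It is infinite if no such $C$ exists. When it is finite, an instance with $\delta(\bA)<\varepsilon^{C(M)}$ can be made solution-free by deleting fewer than $\varepsilon|G|$ elements from each set, namely the entries of a maximal matching. Conversely, destroying a matching takes one deletion for each of its members, so $C(M)$ is the best exponent in such a removal statement.

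Green \cite{green} proved a removal lemma with tower-type bounds for the \emph{$k$-cycle equation} $x_1+\dots+x_k=0$. Kr\'al', Serra and Vena \cite{ksv} and Shapira \cite{shapira} treated arbitrary systems by hypergraph removal. The polynomial bounds involve the constant $c_q(\beta)$, defined for $0<\beta<1/2$ by
\begin{equation}\label{eq:c}
 q^{\,1-c_q(\beta)}=\min_{0<t\le1}\frac{1+t+\dots+t^{q-1}}{t^{(q-1)\beta}} .
\end{equation}
It is positive (Appendix~\ref{app:values}). Fox and Lov\'asz \cite{fl} showed that the exponent for $k=3$ is $1+1/c_p(1/3)$, using the bounds for tri-colored sum-free sets in \cite{bccgnsu,kss}. For $k\ge4$, Fox, Lov\'asz and Sauermann \cite{fls} proved the upper bound $1+(k-2)/c_p(1/3)$ and left the optimal exponent open. The $k$-colored sum-free sets of Lov\'asz and Sauermann \cite{ls} give the lower bound $1+(k-2)/c_p(1/k)$.

For systems of equations, Sauermann \cite{sauermann} and Gijswijt \cite{gijswijt} proved exponential bounds for a single set without nondegenerate solutions. Following \cite{gijswijt}, call $M$ \emph{tame} if, for every $t\ge1$, any $t$ linearly independent vectors in its row space have at least $2t+1$ coordinates in the union of their supports. We do not require the rows to sum to zero. For general tame systems we know of no earlier removal bound beyond those given by regularity methods.

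\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}
\item For every prime $p$ and every $k\ge3$, the removal exponent of $x_1+\dots+x_k=0$ over $\F_p$ is exactly
\[
 1+\frac{k-2}{c_p(1/k)} .
\]
\item Every tame $m\times k$ matrix $M$ over $\F_q$ has finite removal exponent. More precisely,
\[
 C(M)\le\frac{k-m}{c_q\bigl(m/(2m+1)\bigr)}\le 2(k-m)(2m+1)^2\ln q .
\]
\end{enumerate}
\end{theorem}

Rescaling the sets shows that part~1 applies to every single equation with $k\ge3$ nonzero coefficients. Table~\ref{tab:values} compares it with the earlier bound. Over $\F_2$ and $\F_3$, the exponent for $4$-cycles is smaller than the exponent for triangles.

\begin{table}[!htbp]
\centering
\caption{Removal exponents of the $k$-cycle equation, rounded to two decimals}
\label{tab:values}
\begin{tabular}{@{}rrrrr@{}}
\toprule
&\multicolumn{2}{c}{$p=2$}&\multicolumn{2}{c}{$p=3$}\\
$k$&Bound in \cite{fl,fls}&Exact value&Bound in \cite{fl,fls}&Exact value\\
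\midrule
$3$&$13.24$&$13.24$&$13.90$&$13.90$\\
$4$&$25.48$&$11.60$&$26.80$&$12.13$\\
$5$&$37.72$&$11.79$&$39.70$&$12.30$\\
\bottomrule
\end{tabular}
\end{table}

\begin{example}
Part~2 applies whenever $k\ge2m+1$ and all $m\times m$ minors of $M$ are nonzero, since $t$ independent vectors of the row space then use at least $k-m+t$ coordinates.

It also applies to the system with one variable for each oriented edge of a graph, whose equations say that the signed sum around every cycle is zero. Here we assume that the graph has a cycle and that each subgraph with $v\ge2$ vertices has $e\le2v-3$ edges. A connected subgraph then satisfies $e\ge2(e-v+1)+1$, and summing over components gives tameness. This covers $K_{3,3}$, the Petersen graph, and all outerplanar graphs with a cycle.
\end{example}

\subsection*{Overview of the Proof}

We measure how freely a typical solution can be moved in the directions of a subspace of $\ker M$. The argument has three steps.

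\begin{enumerate}
\item \textbf{A rank bound for isolated solutions.} Section~\ref{sec:regular} reduces to instances in which all elements lie in equally many solutions. Section~\ref{sec:rank} splits the variables into two groups and records the solutions in a matrix. Solutions that are alone in their row and column contribute to its rank, while the polynomial method bounds that rank by a small fraction of the number of solutions (Lemma~\ref{lem:isolated}). All $k$ variables share the degree of the polynomial. This is why $c_p(1/k)$ appears in place of $c_p(1/3)$.

\item \textbf{Sampling.} Section~\ref{sec:sampling} applies the rank bound inside the cosets of a random subspace. It follows that one of the two groups supports a nonzero space of plentiful moves (Proposition~\ref{prop:cheap}).

\item \textbf{Spanning.} The cost of moving in a subspace is submodular, so plentiful moves can be combined. Section~\ref{sec:span} shows that they span enough directions, using symmetry for cycles and the matroid union theorem for tame systems.
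\end{enumerate}

Subspace sampling and the use of high powers of an instance come from \cite{fl}. The degree count is that of \cite{clp,eg} in Tao's symmetric form \cite{tao}. Gijswijt \cite{gijswijt} earlier combined a rank estimate, sampling and disjoint column bases for tame systems in a single set. Karingula and Lovett \cite{kl} proved that tensors of longer progressions have full slice rank, a phenomenon related to Lemma~\ref{lem:isolated}. Lemma~\ref{lem:core} is the standard argument behind Harder--Narasimhan filtrations \cite{hn}.

\section{Regular Instances and Their Deficiency}\label{sec:regular}

This section makes the solutions evenly distributed over each set and introduces the quantity that we estimate.

Fix $M$ and put $K=\ker M\subseteq\F_q^k$. For $S\subseteq[k]=\{1,\dots,k\}$, let $K_S$ consist of the vectors of $K$ that vanish outside $S$. We regard $x\in G^k$ as a $k\times n$ matrix with rows $x_1,\dots,x_k$. For subspaces $W\subseteq\F_q^k$ and $U\subseteq G$, let $W\otimes U$ be the space of matrices whose columns lie in $W$ and whose rows lie in $U$. Thus $Mx=0$ means $x\in K\otimes G$. Until the appendices, logarithms and entropies have base $q$.

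The \emph{product} of instances $\bA$ in $G$ and $\bA'$ in $G'$ is the instance $(A_j\times A_j')_{j\in[k]}$ in $G\times G'$. Its solution set is $\Sol(\bA)\times\Sol(\bA')$, so $\delta$ is multiplicative.

\begin{definition}[Regular instance]
An instance is \emph{regular} if there are integers $L,\Delta\ge1$ such that, for every $j$, the set $A_j$ has $L$ elements and each of them is the $j$-th entry of exactly $\Delta$ solutions. We then write $D=D(\bA)=n-\log L$.
\end{definition}

Products of regular instances are regular, and $D$ is additive under products.

\begin{lemma}[Regularization]\label{lem:regular}
Let $C>0$. If every regular instance satisfies $\delta\ge q^{-CD}$, then $C(M)\le C$.
\end{lemma}
\begin{proof}
Let $\bA$ have a matching $x^{(1)},\dots,x^{(L)}$ with $L\ge1$, and let $N$ be a multiple of $L$. Let $B_j\subseteq A_j^N$ consist of the words in which each of $x_j^{(1)},\dots,x_j^{(L)}$ occurs exactly $N/L$ times. All the sets $B_j$ have the same size, which is $L^{N-o(N)}$.

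The instance $\bB=(B_1,\dots,B_k)$ has a solution, obtained by listing each member of the matching $N/L$ times. Simultaneous permutation of the $N$ positions preserves $\Sol(\bB)$ and is transitive on each $B_j$. Hence $\bB$ is regular, and
\[
 \delta(\bA)^N\ge\delta(\bB)\ge\bigl(L^{N-o(N)}/|G|^N\bigr)^C .
\]
Take $N$-th roots and let $N\to\infty$.
\end{proof}

\begin{definition}[Deficiency]
Let $\bA$ be regular and let $X$ be uniformly distributed on $\Sol(\bA)$. For a subspace $W\subseteq K$ and a solution $x$, put
\[
 N_W(x)=\bigl|\Sol(\bA)\cap(x+W\otimes G)\bigr|,\qquad
 \df(W)=n\dim W-\E\log N_W(X).
\]
\end{definition}

\begin{lemma}[Properties of the deficiency]\label{lem:def}\leavevmode
\begin{enumerate}
\item We have $0\le\df(W)\le n\dim W$ and $\delta(\bA)=q^{-\df(K)}$.
\item For each $W$, the number $\df(W)$ is additive under products of instances.
\item For all $W,W'\subseteq K$,
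\[
 \df(W+W')+\df(W\cap W')\le\df(W)+\df(W').
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part~1 follows from $1\le N_W(x)\le q^{n\dim W}$ and $N_K(x)=|\Sol(\bA)|$. Part~2 holds because $N_W$ is multiplicative under products.

For part~3, let $X_W$ be the coset $X+W\otimes G$. Given this coset, $X$ is uniform on $N_W(X)$ solutions. Therefore
\[
 \df(W)=n\dim W-H(X)+H(X_W).
\]
The pair $(X_W,X_{W'})$ carries the same information as $X_{W\cap W'}$, and each of its two entries determines $X_{W+W'}$. Subadditivity of entropy conditional on $X_{W+W'}$ gives
\[
 H(X_{W\cap W'})+H(X_{W+W'})\le H(X_W)+H(X_{W'}).
\]
The dimension terms satisfy the same relation with equality.
\end{proof}

\section{Bounding Isolated Solutions by Matrix Rank}\label{sec:rank}

We now prove the only algebraic estimate of the paper.

As a model, take $x_1+x_2+x_3+x_4=0$. The usual slice rank argument applies when each entry of a solution determines the other three. We assume only that $(x_1,x_2)$ and $(x_3,x_4)$ determine each other. An element may then lie in exponentially many solutions, yet we obtain the same exponential bound on $L$.

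Throughout this section and the next, fix disjoint nonempty sets $S_1,S_2\subseteq[k]$ whose union $S$ has more than $2m$ elements, and put
\begin{equation}\label{eq:setup}
 \beta=m/|S|,\qquad c=c_q(\beta).
\end{equation}

\begin{definition}[Isolated solution]
Let $U$ be a subspace of $G$. A solution $x$ is \emph{$U$-isolated} if it is the only solution in $x+K_{S_1}\otimes U$ and the only solution in $x+K_{S_2}\otimes U$.
\end{definition}

\begin{lemma}[Few solutions are isolated]\label{lem:isolated}
In a regular instance, the proportion of solutions that are $U$-isolated is at most $k\,q^{D-c\dim U}$.
\end{lemma}
\begin{proof}
Put $u=\dim U$ and fix a basis of $U$.

\emph{Pivots.} For a coset $Q$ of $U$, let $P(Q)$ be the space of polynomial functions on $Q$ of degree at most $(q-1)\beta u$. This space does not depend on the choice of origin in $Q$. It is spanned by monomials with all exponents below $q$. For $0<t\le1$, each such monomial of total degree $e\le(q-1)\beta u$ has $t^{e-(q-1)\beta u}\ge1$. Summing over monomials and using \eqref{eq:c} gives
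\[
 \dim P(Q)\le q^{(1-c)u}.
\]
Each point of $Q$ defines an evaluation functional on $P(Q)$. For each $j\in S$ and each coset $Q$, choose a maximal subset of $A_j\cap Q$ whose functionals are linearly independent, and call its elements \emph{pivots} of $A_j$. There are $q^{n-u}$ cosets, so $A_j$ has at most $q^{n-cu}$ pivots.

Let $F_j(Q)$ be the space of functions $f:A_j\cap Q\to\F_q$ satisfying $\sum_a f(a)g(a)=0$ for all $g\in P(Q)$. The functional of every non-pivot is a combination of those of the pivots. Hence arbitrary values on the non-pivots of $A_j\cap Q$ extend to a member of $F_j(Q)$.

\emph{Cells.} Partition $\Sol(\bA)$ into \emph{cells}, its nonempty intersections with the cosets of $K_S\otimes U$. Fix a cell and a solution $x$ in it, and put $Q_j=x_j+U$. Take $y\in\prod_{j\in S}(A_j\cap Q_j)$ and complete it by the entries of $x$ outside $S$. The completed tuple lies in the cell exactly when $\sum_{j\in S}M_{ij}(y_j-x_j)=0$ for every $i$. If $z_{j1},\dots,z_{ju}$ are the coordinates of $y_j-x_j\in U$, the indicator of this condition is
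\[
 \Phi(y)=\prod_{i=1}^m\prod_{l=1}^u\Bigl(1-\Bigl(\sum_{j\in S}M_{ij}z_{jl}\Bigr)^{q-1}\Bigr).
\]
Its degree is at most $(q-1)mu$. So each of its monomials has degree at most $(q-1)\beta u$ in the coordinates of some $y_j$. Summing over that variable first, one monomial at a time, gives
\begin{equation}\label{eq:vanish}
 \sum_y\Phi(y)\prod_{j\in S}f_j(y_j)=0\qquad\text{whenever }f_j\in F_j(Q_j)\text{ for all }j\in S.
\end{equation}

\emph{The matrix of a cell.} For $a=1,2$, let $Z_a$ be the set of restrictions to $S_a$ of the solutions in the cell. Let $T$ be the $Z_1\times Z_2$ matrix of values of $\Phi$. It contains every nonzero value of $\Phi$. A $U$-isolated solution gives an entry $1$ that is the only nonzero entry in its row and in its column. Thus
\begin{equation}\label{eq:ranklower}
 \#\{U\text{-isolated solutions in the cell}\}\le\rank T .
\end{equation}

Let $E_a\subseteq\F_q^{Z_a}$ be spanned by the restrictions to $Z_a$ of the products $\prod_{j\in S_a}f_j(y_j)$ with $f_j\in F_j(Q_j)$. By \eqref{eq:vanish}, the bilinear form $T$ vanishes on $E_1\times E_2$. So $T$ maps $E_2$ into the annihilator of $E_1$, and
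\begin{equation}\label{eq:rankupper}
 \rank T\le\codim E_1+\codim E_2 .
\end{equation}
Call $w\in Z_a$ \emph{clean} if none of its entries is a pivot of the corresponding set. For a clean $w$, choose each $f_j$ to be $1$ at $w_j$ and $0$ at all other non-pivots. The resulting product is $1$ at $w$ and $0$ at every other clean element of $Z_a$. Hence $\codim E_a$ is at most the number of elements of $Z_a$ that are not clean. Every element of $Z_a$ extends to a solution in the cell, so
\begin{equation}\label{eq:codim}
 \codim E_a\le\sum_{j\in S_a}\#\{\text{solutions in the cell whose $j$-th entry is a pivot of }A_j\}.
\end{equation}

\emph{Summation.} Combine \eqref{eq:ranklower}--\eqref{eq:codim} and sum over the cells. The pivots were chosen independently of the cell, and each pivot of $A_j$ is the $j$-th entry of $\Delta$ solutions. There are therefore at most $|S|q^{n-cu}\Delta$ isolated solutions, out of a total of $L\Delta=q^{n-D}\Delta$.
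\end{proof}

\section{Finding a Subspace of Small Deficiency}\label{sec:sampling}

Next we choose $U$ at random in a high power of the instance. Lemma~\ref{lem:isolated} then becomes a bound on the deficiency with no error term.

\begin{proposition}[Small deficiency on one side]\label{prop:cheap}
Let $\bA$ be regular, and let $S_1,S_2,c$ be as in \eqref{eq:setup}. There is a nonzero subspace $W$, contained in $K_{S_1}$ or in $K_{S_2}$, such that
\[
 \df(W)\le\frac Dc\,\dim W .
\]
\end{proposition}
\begin{proof}
Let $\mathcal W$ be the finite family of nonzero subspaces contained in $K_{S_1}$ or in $K_{S_2}$. It is nonempty, since one of $S_1,S_2$ has more than $m$ elements. Suppose the conclusion fails. Then there is $\mu>D/c$ such that
\begin{equation}\label{eq:suppose}
 \df(W)>\mu\dim W\qquad\text{for all }W\in\mathcal W .
\end{equation}
Lemma~\ref{lem:def}(1) gives $\mu<n$.

Let $X$ be a uniformly random solution of the $N$-th power $\bA^N$, and let $N_W(X)$ refer to that instance. Then $\log N_W(X)$ is a sum of $N$ independent, identically distributed, bounded random variables of mean $n\dim W-\df(W)$. Put $s=\lceil(n-\mu)N\rceil$. By \eqref{eq:suppose} and the weak law of large numbers,
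\begin{equation}\label{eq:lln}
 \sum_{W\in\mathcal W}N_W(X)\,q^{-s\dim W}\longrightarrow0\qquad\text{in probability as }N\to\infty .
\end{equation}

Independently of $X$, let $U$ be the kernel of a uniformly random linear map $G^N\to\F_q^s$. We always have $\dim U\ge\mu N-1$. Fix $X$, and consider another solution $y$ that differs from it only in $S_1$, or only in $S_2$. The column space $W$ of the matrix $y-X$ belongs to $\mathcal W$, and $y$ is counted by $N_W(X)$. The row space of $y-X$ also has dimension $\dim W$, so it lies in $U$ with probability $q^{-s\dim W}$. By the union bound, the conditional probability that $X$ is not $U$-isolated is at most the sum in \eqref{eq:lln}. It is also at most $1$, so the unconditional probability tends to zero.

For every large $N$, some choice of $U$ therefore isolates at least half of the solutions. Lemma~\ref{lem:isolated}, applied to $\bA^N$, gives
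\[
 \tfrac12\le k\,q^{DN-c(\mu N-1)} .
\]
The right side tends to zero because $c\mu>D$. This is a contradiction.
\end{proof}

\section{Spanning the Solution Space}\label{sec:span}

Proposition~\ref{prop:cheap} supplies one subspace without saying which. This section passes from that subspace to all of $K$.

\subsection{Largest Minimizers}

Fix a regular instance and a real number $\lambda$, and put $\psi(W)=\df(W)-\lambda\dim W$. By Lemma~\ref{lem:def}, this function is submodular and $\psi(0)=0$.

\begin{lemma}[Largest minimizer]\label{lem:core}
For every subspace $Y\subseteq K$, there is a minimizer $Y^*$ of $\psi$ among the subspaces of $Y$ that contains all other such minimizers. It has the following properties.
\begin{enumerate}
\item We have $\df(Y^*)\le\lambda\dim Y^*$.
\item If some nonzero $W\subseteq Y$ has $\psi(W)\le0$, then $Y^*\ne0$.
\item If $Y_1\subseteq Y_2$, then $Y_1^*\subseteq Y_2^*$.
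\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_1\subseteq Y_2$, and let $W_i$ minimize $\psi$ among the subspaces of $Y_i$. Since $W_1\cap W_2\subseteq Y_1$,
\[
 \psi(W_1+W_2)\le\psi(W_2)+\psi(W_1)-\psi(W_1\cap W_2)\le\psi(W_2).
\]
So $W_1+W_2$ is a minimizer in $Y_2$. Taking $Y_1=Y_2$ shows that the largest minimizer exists, and the general case gives part~3. Part~1 follows from $\psi(Y^*)\le\psi(0)$. For part~2, if the minimum is negative then $Y^*\ne0$. If it is zero, then $W$ is a minimizer and $W\subseteq Y^*$.
\end{proof}

\subsection{Zero-Sum Cycles}

\begin{proposition}[Counting cycles]\label{prop:cycle}
Let $M=(1,\dots,1)$ have length $k\ge3$, and let $c=c_q(1/k)$. Every regular instance satisfies
\[
 \df(K)\le\Bigl(1+\frac{k-2}{c}\Bigr)D .
\]
\end{proposition}
\begin{proof}
Replace $\bA$ by the product of the $k!$ instances obtained by permuting its sets. This multiplies both $\df(K)$ and $D$ by $k!$. By Lemma~\ref{lem:def}(2), the new deficiency is invariant under all permutations of the $k$ coordinates. We may therefore assume this invariance.

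Put $\lambda=D/c$. We claim that for some $i$ the $(k-2)$-dimensional space $Y=K_{[k]\setminus\{i\}}$ satisfies $Y^*=Y$. Apply Proposition~\ref{prop:cheap} with $S_1=\{1,2\}$ and $S_2=\{3,\dots,k\}$. By Lemma~\ref{lem:core}(2), there is $a\in\{1,2\}$ with $K_{S_a}^*\ne0$.
\begin{itemize}
\item If $k=3$, then $K_{S_2}=0$ and $K_{S_1}$ is a line. The claim holds with $i=3$.
\item If $k\ge4$, choose distinct $i,i'\notin S_a$ and a nonzero $v\in K_{S_a}^*$. By Lemma~\ref{lem:core}(3), $v\in Y^*$. Since $Y^*$ is unique, it is invariant under all coordinate permutations fixing $i$. Choose $j\in S_a$ with $v_j\ne0$. As $v_{i'}=0$, subtracting from $v$ its image under the transposition of $j$ and $i'$ gives a nonzero multiple of $e_j-e_{i'}$. The images of this vector under the permutations fixing $i$ span $Y$. Hence $Y^*=Y$.
\end{itemize}
Lemma~\ref{lem:core}(1) now gives $\df(Y)\le(k-2)D/c$.

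The number $N_Y(x)$ counts the solutions with $i$-th entry $x_i$, so it equals $\Delta$. Consequently
\[
 \df(K)=n(k-1)-\log(L\Delta)=D+\df(Y),
\]
which proves the proposition.
\end{proof}

\subsection{Tame Systems}

We use the following case of the matroid union theorem \cite[Chapter~42]{schrijver}. In a matroid on $[k]$ with rank function $r$, the largest size of a union of two independent sets is
\begin{equation}\label{eq:union}
 \min_{J\subseteq[k]}\bigl(k-|J|+2r(J)\bigr).
\end{equation}

\begin{lemma}[Leaving a hyperplane]\label{lem:tame}
Let $M$ be tame and let $K_0$ be a subspace of codimension one in $K$. There are disjoint nonempty sets $S_1,S_2\subseteq[k]$ with $|S_1|+|S_2|=2m+1$ and $K_{S_1}\cap K_0=K_{S_2}\cap K_0=0$.
\end{lemma}
\begin{proof}
Add one row to $M$ to obtain a matrix $M'$ of rank $m+1$ with kernel $K_0$. Let $r(J)$ and $r'(J)$ be the ranks of the columns indexed by $J$ in $M$ and in $M'$. We check that $k-|J|+2r'(J)\ge2m+1$ for every $J$.

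If $r(J)<m$, the vectors of the row space of $M$ that vanish on $J$ form a space of dimension $m-r(J)$. Tameness gives $k-|J|\ge2(m-r(J))+1$, which suffices since $r'(J)\ge r(J)$. If $r(J)=m$ and $J\ne[k]$, the inequality is immediate. If $J=[k]$, then $r'(J)=m+1$.

By \eqref{eq:union}, $M'$ has two disjoint independent sets of columns $S_1,S_2$ of total size $2m+1$. Each has at most $m+1$ elements, so both are nonempty. Independence of $S_a$ says precisely that no nonzero vector of $K_0$ is supported on $S_a$.
\end{proof}

\begin{proposition}[Counting solutions of a tame system]\label{prop:tame}
Let $M$ be tame and let $c=c_q(m/(2m+1))$. Every regular instance satisfies $\df(K)\le(k-m)D/c$.
\end{proposition}
\begin{proof}
Call a one-dimensional subspace $W\subseteq K$ \emph{cheap} if $\df(W)\le D/c$. Suppose that all cheap subspaces lie in a subspace $K_0$ of codimension one, and take $S_1,S_2$ from Lemma~\ref{lem:tame}. Both $K_{S_1}$ and $K_{S_2}$ meet $K_0$ trivially, so they have dimension at most one. By Proposition~\ref{prop:cheap}, one of them is cheap, contrary to the choice of $K_0$.

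Thus $K$ is a direct sum of $k-m$ cheap subspaces. Repeated use of Lemma~\ref{lem:def}(3) gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\delta=q^{-\df(K)}$, both upper bounds follow from Lemma~\ref{lem:regular} and Propositions~\ref{prop:cycle} and~\ref{prop:tame}. The last inequality of part~2 follows from \eqref{eq:hoeffding} below.

For the lower bound in part~1, put $c=c_p(1/k)$. Lov\'asz and Sauermann \cite{ls} proved that, for fixed $p$ and $k\ge3$, there are $L\ge p^{(1-c-o(1))n}$ tuples $x^{(1)},\dots,x^{(L)}\in(\F_p^n)^k$ such that
\[
 x_1^{(i_1)}+\dots+x_k^{(i_k)}=0\quad\Longleftrightarrow\quad i_1=\dots=i_k .
\]
Let $A_j$ be the set of their $j$-th entries. The $L$ tuples form a matching and are the only solutions. Hence $\varepsilon\ge p^{-(c+o(1))n}$ and $\delta=\varepsilon p^{-(k-2)n}$. If $\delta\ge\varepsilon^C$ for every $n$, then $C>1$ and $(C-1)(c+o(1))\ge k-2$. Therefore $C\ge1+(k-2)/c$.
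\end{proof}

Taking all the sets equal gives Gijswijt's theorem \cite{gijswijt} with an explicit exponent.

\begin{corollary}
Let $M$ be tame with all row sums zero, and put $C=2(k-m)(2m+1)^2\ln q$. Every $A\subseteq\F_q^n$ of density greater than $q^{-(n-k+m)/C}$ contains a solution of $Mx=0$ that satisfies no homogeneous linear equation outside the row space of $M$.
\end{corollary}
\begin{proof}
The tuples $(a,\dots,a)$ with $a\in A$ form a matching. By Theorem~\ref{thm:main}, $A^k$ contains more than $q^{k-m}|G|^{k-m-1}$ solutions. A solution satisfying a further equation lies in $K_0\otimes G$ for some subspace $K_0$ of codimension one in $K$. There are fewer than $q^{k-m}$ such subspaces, and each accounts for at most $|G|^{k-m-1}$ solutions.
\end{proof}

\appendix

\section{The Cap-Set Growth Constant as a Counting Exponent}\label{app:cap}

We verify the equivalence stated in the introduction. The proof is the standard averaging argument of Varnavides \cite{varnavides}. Put $\gamma=1-\log_3\Lambda$, which is positive by \cite{eg}. For $B\subseteq\F_3^n$, let $\tau(B)$ be the number of zero-sum triples in $B^3$ divided by $9^n$.

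\begin{proposition}
Every $B\subseteq\F_3^n$ of density $\alpha>0$ satisfies $\tau(B)\ge\alpha^{1+1/\gamma}$. No smaller exponent has this property.
\end{proposition}
\begin{proof}
Products of cap sets are cap sets, so $r_3(d)\le3^{(1-\gamma)d}$ for every $d$. Let $d$ be the least integer with $3^{-\gamma d}\le\alpha/2$. If $d>n$, the constant triples give $\tau(B)\ge\alpha3^{-d}$.

If $d\le n$, take a uniformly random affine subspace $Q$ of dimension $d$. The set $B\cap Q$ contains at least $|B\cap Q|-r_3(d)$ lines, since deleting a point from each line leaves a cap set. Its expected number of lines is thus at least $\alpha3^d/2$. A given line lies in $Q$ with probability at most $9^{d-n}$ and yields six zero-sum triples. Again $\tau(B)\ge\alpha3^{-d}$.

By minimality of $d$, we have $\tau(B)\ge\frac13\alpha(\alpha/2)^{1/\gamma}$. Applying this to $B^N$ and letting $N\to\infty$ removes the constant factor. Conversely, a largest cap set has $\alpha=3^{-(\gamma+o(1))n}$ and $\tau(B)=\alpha3^{-n}$.
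\end{proof}

The bounds of \cite{lu} and \cite{eg} place this exponent between $4.69$ and $13.91$.

\section{Estimates for the Constants}\label{app:values}

Let $\xi$ be uniform on $\{0,1/(q-1),\dots,1\}$, and substitute $t=e^{-s/(q-1)}$ in \eqref{eq:c}. Hoeffding's lemma \cite{hoeffding} gives $\E e^{-s(\xi-1/2)}\le e^{s^2/8}$. Hence, for all $s\ge0$,
\[
 q^{-c_q(\beta)}\le\E e^{-s(\xi-\beta)}\le\exp\bigl(-s(\tfrac12-\beta)+s^2/8\bigr).
\]
The choice $s=4(\frac12-\beta)$ yields
\begin{equation}\label{eq:hoeffding}
 c_q(\beta)\ge\frac{(1-2\beta)^2}{2\ln q}.
\end{equation}

For Table~\ref{tab:values}, take $\beta=1/k$ and differentiate in \eqref{eq:c}. When $p=2$ the minimum occurs at $t=1/(k-1)$, so $c_2(1/k)=1-H_2(1/k)$, where $H_2$ is the binary entropy function. When $p=3$ it occurs at the positive root of $(2k-2)t^2+(k-2)t-2=0$. The values, to five decimals, are
\[
\begin{array}{c|ccc}
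 k&3&4&5\\ \hline
 c_2(1/k)&0.08170&0.18872&0.27807\\
 c_3(1/k)&0.07751&0.17966&0.26556
\end{array}
\]

\end{document}
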